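\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\title{Explicit Hyperbolic Hypersurfaces of Degree $8n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geqslant 1$ and every $d\geqslant 8n$ we write down an equation of degree $d$, with coefficients in $\mathbb{Z}[\tau]$, which defines a smooth Kobayashi hyperbolic hypersurface of $\PP^{n+1}$ for all large $\tau$. The proof reduces hyperbolicity to a sharp Picard theorem for polynomials whose coefficients are entire functions. We also obtain explicit smooth hypersurfaces of linear degree with hyperbolically embedded complement.
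\end{abstract}

\section{Introduction}

This paper deals with two construction problems in projective space: finding equations of low degree for hyperbolic hypersurfaces, and for hypersurfaces with hyperbolic complement. Hyperbolic hypersurfaces $X\subset\PP^{n+1}$ of arbitrary dimension $n$ were first constructed by K.~Masuda and J.~Noguchi \cite{MN96}. The degree was lowered to $16n^2$ in \cite{SY97} and to $4n^2$ in \cite{SZ02a}. The best published construction for large $n$ is that of D.~T.~Huynh. It uses the deformation method of M.~Zaidenberg \cite{Zai89}, as developed in \cite{SZ02b}, \cite{Duv04} and \cite{Huy16a}.

\begin{theorem}\label{huynh}
\emph{(\cite{Huy16b} Main Theorem)}
A union of at least $\left(\frac{n+3}{2}\right)^2$ hyperplanes in general position in $\PP^{n+1}$ has arbitrarily small hyperbolic deformations.
\end{theorem}

On the other side, S.~Kobayashi \cite{Kob70} conjectured that general hypersurfaces of high degree are hyperbolic. This was proved in \cite{Siu15} and \cite{Bro17}, and with a polynomial degree bound in \cite{BK24}. Recently B.~Guo, L.~Hou and S.-Y.~Xie reached the optimal degree outside a set of measure zero.

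\begin{theorem}\label{ghx}
\emph{(\cite{GHX26} Theorem 1.1)}
If $n$ is large enough and $d\geqslant 2n$, then almost every hypersurface of degree $d$ in $\PP^{n+1}$ is hyperbolic.
\end{theorem}

Such a statement gives no information on a prescribed equation, or on a prescribed one-parameter family of equations. The authors of \cite{GHX26} report that they first tried to solve the following problem, by the deformation method among others, and obtained no example.

\begin{problem}\label{problem}
Construct explicit hyperbolic hypersurfaces of degree $O(n)$ in $\PP^{n+1}$.
\end{problem}

We solve this problem in every degree $d\geqslant 8n$, in Theorem \ref{main} and Corollary \ref{smooth}. Our bound is lower than that of Theorem \ref{huynh} for $n\geqslant 26$. It is within a factor four of the optimal one, since hypersurfaces of degree less than $2n$ contain lines. The examples are explicit in the same sense as those of R.~Brody and M.~Green \cite{BG77}: the equation is given by a formula with one parameter, and hyperbolicity holds beyond a threshold for this parameter. We do not compute the threshold.

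The proof has two parts. The equation degenerates to a union of \emph{double} hyperplanes, and we show that a limit of entire curves can meet most of these hyperplanes only along prescribed subspaces of codimension two. As in \cite{Duv04} and \cite{Huy16b}, the terms of the equation are indexed by the strata of the arrangement and have very different sizes. Doubling the hyperplanes allows us to obtain a separate condition for each of them, even at points where many of them meet. It then remains to exclude the limit curves. For our choice of hyperplanes this becomes a question about a polynomial $Q(x)$ with entire coefficients: for how many $\alpha$ can $Q(\alpha)=0$ force $Q(\alpha+1)=0$? Theorem \ref{picard} gives the exact answer.

The last section is about complements in $\PP^N$, for which \cite{SZ02a} provides examples of degree $4N^2-2N+1$. A variant of our equation gives a pencil all of whose members are hyperbolic. From it we deduce, in Corollary \ref{complement}, smooth hypersurfaces of degree $24N-6$ with complete hyperbolic and hyperbolically embedded complement.

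Throughout, $N=n+1\geqslant 2$, and an entire curve is a nonconstant holomorphic map defined on $\C$. We view $\PP^N$ as the space of nonzero polynomials $c_0+c_1x+\cdots+c_Nx^N$ up to scalars. We write $\mathcal{O}$ for the ring of entire functions of a variable $z$, and $\mathcal{M}$ for its field of fractions. A polynomial $Q\in\mathcal{O}[x]$ is called \emph{reduced} if its coefficients have no common zero. Thus a holomorphic map $\C\to\PP^N$ is represented by a reduced $Q$ of degree at most $N$. For $\alpha\in\C$, the value $Q(\alpha)$ is an entire function of $z$. The zero set of $u\in\mathcal{O}$ is denoted $Z(u)$.

\section{Preliminaries}

\subsection{Sequences of entire curves}

By Brody's theorem \cite{Bro78}, a compact complex space is Kobayashi hyperbolic if and only if it contains no entire curve. We will need the underlying rescaling lemma together with convergent representatives.

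\begin{lemma}\label{brody}
Let $(f_\nu)$ be a sequence of entire curves in $\PP^N$. After extraction and affine changes of the variable, $(f_\nu)$ converges locally uniformly to an entire curve $f$. If $Q$ is a reduced representative of $f$, then on discs exhausting $\C$ the $f_\nu$ have holomorphic representatives $Q_\nu$ which converge locally uniformly to $Q$.
\end{lemma}

\begin{proof}
The first assertion is the affine form of Brody's lemma (see \cite{Huy16b}, Section 2.1). The coefficients of $Q$ have no common zero, so they generate the unit ideal of $\mathcal{O}$. Hence there is a linear form $\ell_z$ on $\C^{N+1}$, holomorphic in $z\in\C$, whose value on $Q$ is identically $1$. The map $(z,[P])\mapsto P/\ell_z(P)$ is holomorphic near the graph of $f$, and we obtain $Q_\nu$ by restricting it to the graph of $f_\nu$.
\end{proof}

Fix real numbers $L_\nu\to+\infty$. In the rest of this subsection, a \emph{sequence} $u=(u_\nu)$ is a sequence of holomorphic functions defined on discs exhausting $\C$.

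\begin{definition}
The order of a sequence $u$ is
$$v(u):=\inf_{K}\ \liminf_{\nu\to\infty}\Big(-\frac{1}{L_\nu}\log\sup_K|u_\nu|\Big)\in[-\infty,+\infty],$$
where $K$ runs over the closed discs of $\C$. We call $u$ regular if $L_\nu^{-1}\log|u_\nu|$ converges in $L^1_{\mathrm{loc}}(\C)$ to a finite constant.
\end{definition}

Clearly $v(u+u')\geqslant\min(v(u),v(u'))$, and $v(uu')\geqslant v(u)+v(u')$ whenever this sum is defined. A locally bounded sequence has nonnegative order, and a sequence of positive order tends to zero locally uniformly. The next lemma lets us divide as well. The use of subharmonic limits of normalized logarithms goes back to A.~Eremenko and M.~Sodin \cite{ES92}.

\begin{lemma}\label{order}
\begin{enumerate}
\item If $p$ is regular, the limit of $L_\nu^{-1}\log|p_\nu|$ is $-v(p)$. In particular, a product of regular sequences is regular, and its order is the sum of their orders.
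\item If $p$ is regular and $u$ is any sequence, then $v(u)\geqslant v(pu)-v(p)$.
\item After extraction, a locally bounded sequence is regular or has order $+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_\nu:=L_\nu^{-1}\log|p_\nu|$ converge in $L^1_{\mathrm{loc}}$ to $-w$. Let $K$ be a closed disc and $K'$ its closed $1$-neighbourhood. The mean value inequality on discs of radius $1$ gives $\sup_K\varphi_\nu\leqslant -w+o(1)$. Averaging over $K$ gives the opposite inequality, and this proves 1). For $z\in K$, the mean value inequality applied to $\log|u_\nu|$ gives
$$\frac{1}{L_\nu}\log|u_\nu(z)|\leqslant\frac{1}{L_\nu}\log\sup_{K'}|p_\nu u_\nu|+w+\frac{1}{\pi}\int_{K'}|\varphi_\nu+w|,$$
which proves 2).

For 3), the subharmonic functions $L_\nu^{-1}\log|u_\nu|$ are bounded above by $o(1)$ on each compact set. By \cite{Hor90}, Theorem 4.1.9, and a diagonal argument, either they tend to $-\infty$ locally uniformly, or a subsequence converges in $L^1_{\mathrm{loc}}(\C)$ to a subharmonic function. This function is nonpositive on $\C$, hence constant.
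\end{proof}

Note that both alternatives in 3), and the value of the order, are preserved by further extraction.

\subsection{Resultants and characteristic functions}\label{resultants}

Let $R$ and $S$ be polynomials of degrees at most $\rho\geqslant 1$ and $\sigma\geqslant 0$. Their resultant $\Res_{\rho,\sigma}(R,S)$ is the determinant of the Sylvester map
$$(A,A')\longmapsto AR+A'S,\qquad \deg A<\sigma,\quad \deg A'<\rho,$$
with values in the polynomials of degree less than $\rho+\sigma$. It is homogeneous of degree $\sigma$ in $R$ and of degree $\rho$ in $S$, and it vanishes if $R$ and $S$ have a common root. We write $R(\infty)$ and $S(\infty)$ for the coefficients of $x^\rho$ in $R$ and of $x^\sigma$ in $S$. If $R(\infty)\neq0$ and $x_1,\ldots,x_\rho$ are the roots of $R$, then
\begin{equation}\label{product}
\Res_{\rho,\sigma}(R,S)=\pm R(\infty)^\sigma S(x_1)\cdots S(x_\rho).
\end{equation}

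\begin{lemma}\label{sylvester}
Suppose that $R,S\in\mathcal{O}[x]$ and that $R$ is reduced. For every finite set $\Lambda\subset\C\cup\{\infty\}$ and every $z_0\in\C$,
$$\ord_{z_0}\Res_{\rho,\sigma}(R,S)\geqslant\sum_{\alpha\in\Lambda}\min\big(\ord_{z_0}R(\alpha),\ \ord_{z_0}S(\alpha)\big).$$
\end{lemma}

\begin{proof}
We may assume that all the $R(\alpha)$, $\alpha\in\Lambda$, vanish at $z_0$. A nonzero binary form of degree $\rho$ has at most $\rho$ zeros, so $|\Lambda|\leqslant\rho$. Therefore the evaluations at the points of $\Lambda$ are independent linear forms on the polynomials of degree less than $\rho+\sigma$, where evaluation at $\infty$ means the coefficient of $x^{\rho+\sigma-1}$. Complete them to a system of linear coordinates. In these coordinates, the row of the Sylvester matrix indexed by $\alpha$ has its entries in the ideal generated by $R(\alpha)$ and $S(\alpha)$.
\end{proof}

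By the Weierstrass product theorem, every nonzero element of $\mathcal{M}[x]$ is proportional over $\mathcal{M}$ to a reduced polynomial, which is unique up to a unit of $\mathcal{O}$. A product of reduced polynomials is reduced. Consequently, if $R$ and $Q$ are reduced and $Q=RU$ in $\mathcal{M}[x]$, then $U$ is reduced.

Let $\|Q\|$ be the largest modulus of the coefficients of $Q$, seen as a function of $z$. For reduced $Q$, Cartan's characteristic function is
$$T(r,Q):=\frac{1}{2\pi}\int_0^{2\pi}\log\|Q\|(re^{i\theta})\,d\theta.$$
In bounded degree, the ratio $\|RU\|/(\|R\|\,\|U\|)$ lies between two positive constants, and so does $\|R(x+j)\|/\|R\|$ for fixed $j$. Hence
\begin{equation}\label{additive}
\begin{aligned}
T(r,RU)&=T(r,R)+T(r,U)+O(1),\\
T(r,R(x+j))&=T(r,R)+O(1).
\end{aligned}
\end{equation}
Suppose that the reduced polynomial $R$ is not proportional to an element of $\C[x]$. Then $T(r,R)\to\infty$. If $R(\alpha)$ and $R(\alpha')$ are not identically zero, the Nevanlinna characteristic of $\psi=R(\alpha)/R(\alpha')$ is at most $T(r,R)+O(1)$. So the lemma on the logarithmic derivative (see \cite{Hay64}) gives
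\begin{equation}\label{lld}
\frac{1}{2\pi}\int_0^{2\pi}\log^+\Big|\frac{\psi'}{\psi}(re^{i\theta})\Big|\,d\theta=o(T(r,R))
\end{equation}
as $r\to\infty$ outside a set of finite measure. For rational $\psi$ this holds because the left hand side is bounded.

\subsection{The equations}\label{equations}

Fix integers $q\geqslant N$ and $d\geqslant 2q$. For $1\leqslant t\leqslant q$, let $h_t$ and $g_t$ be the linear forms on $\PP^N$ given by evaluation at $2t$ and at $2t+1$:
$$h_t:=\sum_{i=0}^N(2t)^ic_i,\qquad g_t:=\sum_{i=0}^N(2t+1)^ic_i.$$
For $I\subset\{1,\ldots,q\}$ and $t\in\{1,\ldots,q\}\setminus I$, set
$$P_{I,t}:=\prod_{l\notin I}h_l\cdot\prod_{l\notin I,\ l>t}h_l,\qquad M_{I,t}:=g_t^{\,d-\deg P_{I,t}}\,P_{I,t},$$
where $l$ runs over $\{1,\ldots,q\}$. Observe that $\deg P_{I,t}\leqslant d-1$. Set also
$$M_0:=h_1^{d-2q}(h_1\cdots h_q)^2.$$
Let $B:=2d+1$, and define
$$\beta_0:=B^{Nq+1},\qquad \beta(a,t):=B^{(N+1-a)q+1-t}\quad(1\leqslant a\leqslant N,\ 1\leqslant t\leqslant q).$$
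Thus $\beta_0=B\beta(1,1)$, and $\beta(a,t)$ is divided by $B$ when $(a,t)$ is replaced by its successor in the lexicographic order. Our two polynomials are
\begin{align}
F_\tau&:=\tau^{\beta_0}M_0+\sum_{1\leqslant|I|\leqslant N}\ \sum_{t\notin I}\tau^{\beta(|I|,t)}M_{I,t},\label{F}\\
F^*_\tau&:=\sum_{0\leqslant|I|\leqslant N-1}\ \sum_{t\notin I}\tau^{\beta(|I|+1,t)}M_{I,t}.\label{Fstar}
\end{align}
They are forms of degree $d$ in $c_0,\ldots,c_N$ with coefficients in $\mathbb{Z}[\tau]$. The second one is needed only for complements.

To an entire curve $f$ in $\PP^N$, with reduced representative $Q$, we attach two subsets of $\{1,\ldots,q\}$:
\begin{align*}
\mathcal{I}(f)&:=\{t\ :\ h_t(Q)\equiv0\},\\
\mathcal{T}(f)&:=\{t\notin\mathcal{I}(f)\ :\ Z(h_t(Q))\subset Z(g_t(Q))\}.
\end{align*}
Any $N$ of the hyperplanes $h_t=0$ meet in a single point, so $|\mathcal{I}(f)|\leqslant N-1$.

\section{A Picard theorem for polynomials with entire coefficients}

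The aim of this section is to bound $|\mathcal{T}(f)|$ from above for every entire curve. In the language of \cite{SZ02b}, this is a non-percolation property. It comes from the following statement.

\begin{theorem}\label{picard}
Let $Q\in\mathcal{O}[x]$ be reduced of degree $k\geqslant1$, and assume that $Q(\alpha)\not\equiv0$ for all $\alpha\in\C$. Then there are at most $4k-2$ complex numbers $\alpha$ such that
\begin{equation}\label{inclusion}
Z(Q(\alpha))\subset Z(Q(\alpha+1)).
\end{equation}
\end{theorem}

\begin{remark}
For $k=1$, condition (\ref{inclusion}) says that the root of $Q$ omits the value $\alpha$, and we recover Picard's theorem. The bound is attained for every $k$. Indeed, take $Q=A_1(x)-e^zA_2(x)$ with $A_1,A_2\in\C[x]$ general of degree $k$. Then (\ref{inclusion}) holds at the $2k$ roots of $A_1A_2$ and at the $2k-2$ roots of $A_1(x)A_2(x+1)-A_1(x+1)A_2(x)$.
\end{remark}

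As in \cite{SZ02b}, Section 2, we compare a truncated second main theorem with the degree of a hypersurface containing the permitted intersections. Here that hypersurface is given by a resultant. The second main theorem is in substance that of Selberg and Valiron for algebroid functions (\cite{Sel34}, \cite{Val31}). We prove the estimate behind it in the form we need.

\begin{lemma}\label{wronskian}
Let $R$ be reduced, irreducible in $\mathcal{M}[x]$, of degree $\rho\geqslant1$, with $R(\alpha)\not\equiv0$ for all $\alpha\in\C$. Let $\Lambda\subset\C$ be finite with $|\Lambda|\geqslant\rho+1$, and let $W:=\Res_{\rho,\rho}(R,\partial_zR)$.
\begin{enumerate}
\item $W\not\equiv0$, and at every point $\ord W\geqslant\sum_{\alpha\in\Lambda}\max(\ord R(\alpha)-1,0)$.
\item Fix $\alpha_0\in\Lambda$. Let $\lambda_\alpha$ be the logarithmic derivative of $R(\alpha)/R(\alpha_0)$, and $\lambda:=\max_{\alpha\in\Lambda}|\lambda_\alpha|$. There is a constant $C$ such that, away from the zeros of the $R(\alpha)$,
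$$|W|\leqslant C\,\lambda^\rho\,\|R\|^{2\rho-|\Lambda|}\prod_{\alpha\in\Lambda}|R(\alpha)|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $W\equiv0$, then $R$ divides $\partial_zR$, by (\ref{product}) and irreducibility. So $\partial_zR\in\mathcal{M}\cdot R$, and $R/R(\infty)$ has constant coefficients. It then has a complex root, which is excluded. The bound on the order is Lemma \ref{sylvester}.

To prove 2), consider a subset $\Lambda'\subset\Lambda$ with $\rho+1$ elements, and its Lagrange interpolation polynomials $\ell_\alpha$. The expression
$$\Phi(y,\xi):=\Res_{\rho,\rho}\Big(\sum_{\alpha\in\Lambda'}y_\alpha\ell_\alpha,\ \sum_{\alpha\in\Lambda'}\xi_\alpha y_\alpha\ell_\alpha\Big)$$
is a polynomial, homogeneous of degree $2\rho$ in $y$ and of degree $\rho$ in $\xi$. It vanishes when $y_\alpha=0$, because $\alpha$ is then a common root. So it is divisible by $\prod_{\alpha\in\Lambda'}y_\alpha$.

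The polynomial $S:=\partial_zR-\frac{\partial_zR(\alpha_0)}{R(\alpha_0)}R$ satisfies $S(\alpha)=\lambda_\alpha R(\alpha)$ for $\alpha\in\Lambda$, and $\Res_{\rho,\rho}(R,S)=W$ by (\ref{product}). Thus $W$ is the value of $\Phi$ at $y_\alpha=R(\alpha)$, $\xi_\alpha=\lambda_\alpha$, and
$$|W|\leqslant C\,\lambda^\rho\,\|R\|^{\rho-1}\prod_{\alpha\in\Lambda'}|R(\alpha)|.$$
One constant serves for the finitely many choices of $\Lambda'$. At a given point $z$, choose for $\Lambda'$ the $\rho+1$ elements for which $|R(\alpha)|$ is smallest. By interpolation, $\|R\|\leqslant C'|R(\alpha)|$ for each of the $|\Lambda|-\rho-1$ others, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{picard}]
Suppose that (\ref{inclusion}) holds on a set $\Lambda$ with $4k-1$ elements.

We first choose a factor of $Q$. Write $Q=R_1\cdots R_m$ with each $R_i$ reduced and irreducible in $\mathcal{M}[x]$. There are an index $i$ and a set $\mathcal{E}\subset[1,\infty)$ of infinite measure on which $T(r,R_i)/\deg R_i$ is the largest of the $m$ analogous ratios. Put $\rho:=\deg R_i$. The polynomials $R_i(x-j)$, $j\in\mathbb{N}$, are pairwise non-proportional, since the sums of their roots are distinct. So only finitely many of them divide $Q$. Let $R$ be the last one which does. Then $R$ divides $Q(x)$ but not $Q(x+1)$, and by (\ref{additive}),
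\begin{equation}\label{dominant}
\rho\,T(r,Q)\leqslant k\,T(r,R)+O(1)\qquad(r\in\mathcal{E}).
\end{equation}
Write $Q=RU$, with $U$ reduced. We have $R(\alpha)\not\equiv0$ for all $\alpha\in\C$, and $|\Lambda|\geqslant k+1\geqslant\rho+1$. So Lemma \ref{wronskian} applies to $R$ and $\Lambda$.

Next we introduce
$$S:=Q(x+1)-Q(x),\qquad V:=\Res_{\rho,k-1}(R,S).$$
Since $R$ is irreducible and does not divide $S$, we have $V\not\equiv0$. Moreover
$$S(\infty)=kQ(\infty)=kR(\infty)U(\infty).$$
If $\alpha\in\Lambda$ and $R(\alpha)$ vanishes at $z_0$, then so does $Q(\alpha)$. By (\ref{inclusion}), so do $Q(\alpha+1)$ and $S(\alpha)$. Lemma \ref{sylvester}, applied to $\Lambda\cup\{\infty\}$, therefore gives
\begin{equation}\label{orderV}
\ord_{z_0}V\geqslant\ord_{z_0}R(\infty)+\big|\{\alpha\in\Lambda:\ z_0\in Z(R(\alpha))\}\big|.
\end{equation}
Now expand the Sylvester determinant along the row of the highest power of $x$. Its only nonzero entries are $R(\infty)$ and $S(\infty)$, the first being absent if $k=1$. Using $\|S\|\leqslant C\|Q\|$ and $|U(\infty)|\leqslant C\|Q\|/\|R\|$, we obtain
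\begin{equation}\label{sizeV}
\begin{aligned}
|V|&\leqslant C\big(|R(\infty)|\,\|R\|^{k-2}\|Q\|^{\rho}+|S(\infty)|\,\|R\|^{k-1}\|Q\|^{\rho-1}\big)\\
&\leqslant C'\,|R(\infty)|\,\|R\|^{k-2}\|Q\|^{\rho}.
\end{aligned}
\end{equation}

Finally, consider
$$\Theta:=\frac{WV}{R(\infty)\prod_{\alpha\in\Lambda}R(\alpha)}.$$
By Lemma \ref{wronskian}.1 and (\ref{orderV}), this is a nonzero entire function. So the mean of $\log|\Theta|$ on the circle of radius $r\geqslant1$ is bounded below. By Lemma \ref{wronskian}.2 and (\ref{sizeV}),
$$|\Theta|\leqslant C\,\lambda^\rho\,\|R\|^{2\rho+k-2-|\Lambda|}\,\|Q\|^\rho.$$
Take logarithms and circle means, and use (\ref{lld}) and (\ref{dominant}). Along a sequence $r\to\infty$ in $\mathcal{E}$ we get
$$0\leqslant\big(2\rho+2k-2-|\Lambda|+o(1)\big)\,T(r,R).$$
Hence $|\Lambda|\leqslant2\rho+2k-2\leqslant4k-2$, a contradiction.
\end{proof}

\begin{corollary}\label{upper}
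Every entire curve $f$ in $\PP^N$ satisfies
$$|\mathcal{T}(f)|\leqslant4(N-|\mathcal{I}(f)|)-2.$$
\end{corollary}

\begin{proof}
Let $Q$ be a reduced representative of $f$. Dividing out its constant roots, write $Q=AQ_1$, where $A\in\C[x]$, the polynomial $Q_1$ is reduced, and $Q_1(\alpha)\not\equiv0$ for all $\alpha\in\C$. The degree $k$ of $Q_1$ is positive because $f$ is not constant. We have $\mathcal{I}(f)=\{t:A(2t)=0\}$. Put $\mathcal{I}':=\{t:A(2t+1)=0\}$, so that
$$|\mathcal{I}(f)|+|\mathcal{I}'|+k\leqslant N.$$
For $t\in\mathcal{T}(f)\setminus\mathcal{I}'$, the polynomial $Q_1$ satisfies (\ref{inclusion}) at $\alpha=2t$. Theorem \ref{picard} gives $|\mathcal{T}(f)|\leqslant|\mathcal{I}'|+4k-2$, which implies the claim.
\end{proof}

\section{Hyperbolic hypersurfaces of linear degree}

We can now answer Problem \ref{problem}. Recall that $N=n+1$ and that $F_\tau$ is defined by (\ref{F}).

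\begin{theorem}\label{main}
Let $n\geqslant1$, $q=4n$ and $d\geqslant8n$. There exists $\tau_0$ with the following property. For every $\tau\in\C$ with $|\tau|\geqslant\tau_0$, and every form $G$ of degree $d$ whose coefficients have modulus at most $1$, the hypersurface
$$\{F_\tau+G=0\}\subset\PP^{n+1}$$
is Kobayashi hyperbolic.
\end{theorem}

\begin{remark}
One may take $G=0$. The extra term serves to ensure smoothness in Corollary \ref{smooth}. The number $\tau_0$ depends only on $n$ and $d$, but it comes from a compactness argument and the proof gives no value for it.
\end{remark}

The main point is a lower bound for $|\mathcal{T}(f)|$ when $f$ is a limit of entire curves lying on these hypersurfaces. With Section \ref{sectioncomplement} in mind, we prove it for all combinations of $F_\tau$ and $F^*_\tau$.

\begin{lemma}\label{lower}
Let $q\geqslant N$ and $d\geqslant2q$. Take $\tau_\nu\to\infty$, forms $G_\nu$ of degree $d$ with bounded coefficients, and complex numbers $\mu_\nu,\mu^*_\nu$ of modulus at most $1$. Assume that $\mu_\nu=1$ for all $\nu$, or that $\mu^*_\nu=1$ for all $\nu$. Suppose that each form
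$$\mu_\nu F_{\tau_\nu}+\mu^*_\nu F^*_{\tau_\nu}+G_\nu$$
vanishes on some entire curve. Then there is an entire curve $f$ in $\PP^N$ with
$$|\mathcal{T}(f)|\geqslant q-2|\mathcal{I}(f)|.$$
If $\mu_\nu=1$ for all $\nu$, then moreover $\mathcal{I}(f)\neq\emptyset$ and the inequality is strict.
\end{lemma}

\begin{proof}
Lemma \ref{brody} gives an entire curve $f$ and representatives $Q_\nu\to Q$. We use orders with respect to $L_\nu:=\log|\tau_\nu|$, and we drop the index $\nu$. A form $P$ in $c_0,\ldots,c_N$ will also denote the locally bounded sequence $(P(Q_\nu))$.

\medskip
\emph{The orders of the hyperplanes.} We treat the coefficient $\mu$ as one more factor, by setting $h_0:=\mu$. For $J\subset\{0,\ldots,q\}$ and $t\in\{1,\ldots,q\}\setminus J$, put $P_{J,t}:=P_{J\setminus\{0\},t}$ and $M_{J,t}:=M_{J\setminus\{0\},t}$. Put $\mu_J:=\mu$ if $0\notin J$, and $\mu_J:=\mu^*$ if $0\in J$. The hypothesis reads
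\begin{equation}\label{equation}
\mu\tau^{\beta_0}M_0+\sum_{1\leqslant|J|\leqslant N}\ \sum_{t}Y_{J,t}+G=0,\qquad Y_{J,t}:=\mu_J\tau^{\beta(|J|,t)}M_{J,t}.
\end{equation}
By Lemma \ref{order}.3, we may assume that each of $h_0,\ldots,h_q$ is regular or of infinite order. The term $Y_{J,t}$ contains the factor $h_l$ for every $l\in\{0,\ldots,q\}\setminus J$. Hence
\begin{equation}\label{term}
v(Y_{J,t})\geqslant\max_{l\notin J}v(h_l)-\beta(|J|,t).
\end{equation}

List the indices $0,\ldots,q$ as $l_1,\ldots,l_{q+1}$ so that the numbers $w_a:=v(h_{l_a})$ satisfy
$$+\infty\geqslant w_1\geqslant w_2\geqslant\cdots\geqslant w_{q+1}\geqslant0.$$
Equation (\ref{equation}) gives $v(\mu M_0)\geqslant\beta_0-\beta(1,1)=2d\,\beta(1,1)$. If $w_1$ is finite, then $v(\mu M_0)\leqslant(d+1)w_1$ by Lemma \ref{order}.1. So in all cases
\begin{equation}\label{first}
w_1>\beta(1,1).
\end{equation}
Let $s$ be the number of positive $w_a$. If $l\geqslant1$ and $v(h_l)>0$, then $l\in\mathcal{I}(f)$. Therefore
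\begin{equation}\label{s}
1\leqslant s\leqslant|\mathcal{I}(f)|+1\leqslant N,\qquad\text{and}\qquad s\leqslant|\mathcal{I}(f)|\ \text{ if }\mu=1.
\end{equation}

Call $t\in\{1,\ldots,q\}$ \emph{exceptional} if, for some $a$ with $1\leqslant a\leqslant s-1$,
$$\frac{\beta(a,t)}{2d}\leqslant w_{a+1}\leqslant\beta(a,t).$$
For fixed $a$ these intervals are pairwise disjoint, since $B>2d$. So there are at most $s-1$ exceptional indices. We will show that every non-exceptional $t\notin\mathcal{I}(f)$ belongs to $\mathcal{T}(f)$. This gives $|\mathcal{T}(f)|\geqslant q-|\mathcal{I}(f)|-(s-1)$, and the lemma then follows from (\ref{s}).

\medskip
\emph{The term attached to $t$.} Fix such a $t$. Let $a\geqslant1$ be the smallest integer with $w_{a+1}\leqslant\beta(a,t)$. Since $w_{s+1}=0$, we have $a\leqslant s$. Put
$$\beta:=\beta(a,t),\qquad I:=\{l_1,\ldots,l_a\}.$$
Note that $t\notin I$, because $v(h_t)=0$. We have
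\begin{align}
w_{a+1}&<\frac{\beta}{2d},\label{small}\\
w_{b+1}&>\beta(b,t)\quad\text{for }1\leqslant b<a,\label{big1}\\
w_b&>\beta(b,t')\quad\text{for }1\leqslant b\leqslant a\text{ and all }t'.\label{big2}
\end{align}
Indeed, (\ref{small}) is obvious if $a=s$, and otherwise it holds because $t$ is not exceptional. Inequality (\ref{big1}) is the minimality of $a$. Inequality (\ref{big2}) follows from (\ref{first}) if $b=1$, and from $w_b>\beta(b-1,t)>\beta(b,t')$ if $b\geqslant2$.

Consider a term $Y_{J,t'}$ of (\ref{equation}) with $(J,t')\neq(I,t)$, and put $b:=|J|$. It falls into one of four cases.
\begin{enumerate}
\item $(b,t')$ comes after $(a,t)$ in the lexicographic order. Then $v(Y_{J,t'})\geqslant-\beta/B$ by (\ref{term}).
\item $b\leqslant a$ and $J\not\subset I$. Then $J$ misses one of $l_1,\ldots,l_b$. By (\ref{term}) and (\ref{big2}), $v(Y_{J,t'})\geqslant w_b-\beta(b,t')>0$.
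\item $J\subset I$, $b<a$ and $t'\geqslant t$. Then $J$ misses one of $l_1,\ldots,l_{b+1}$. By (\ref{term}) and (\ref{big1}), $v(Y_{J,t'})\geqslant w_{b+1}-\beta(b,t)>0$.
\item $J\subset I$ and $t'<t$. Then the form $M_{J,t'}$ is divisible by
$$h_tP_{I,t}=\prod_{l\notin I,\ l\geqslant1}h_l\cdot\prod_{l\notin I,\ l\geqslant t}h_l.$$
\end{enumerate}
The form $M_0$ is divisible by $h_tP_{I,t}$ as well. Let $E$ be the sum of $G$ and of all terms in the first three cases. Then $v(E)\geqslant-\beta/B$.

\medskip
\emph{Division.} Put $p:=\mu_IP_{I,t}$. If $0\in I$, then $v(\mu)>0$, so we are in the case $\mu^*=1$, and $\mu_I=1$. If $0\notin I$, then $\mu_I=h_0$. In both cases $p$ is a product of at most $d$ sequences $h_l$ with $l\notin I$. Each of them has order at most $w_{a+1}<\infty$, so it is regular. By Lemma \ref{order}.1 and (\ref{small}), $p$ is regular and $v(p)<\beta/2$. In particular $\mu_I\neq0$ for large $\nu$.

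Let $e:=d-\deg P_{I,t}\geqslant1$. Collecting in (\ref{equation}) the terms divisible by $h_tP_{I,t}$, we find a sequence $A$ of holomorphic functions such that
$$\tau^\beta\,p\cdot(g_t^{\,e}-h_tA)+E=0.$$
By Lemma \ref{order}.2,
$$v(g_t^{\,e}-h_tA)\geqslant\beta+v(E)-v(p)>\beta-\frac{\beta}{B}-\frac{\beta}{2}>0.$$
Thus $h_t(Q_\nu)A_\nu$ converges locally uniformly to $g_t(Q)^e$. Let $z_0$ be a zero of $h_t(Q)$. Since $h_t(Q)\not\equiv0$, Hurwitz's theorem gives zeros $z_\nu$ of $h_t(Q_\nu)$ which tend to $z_0$. Evaluating at $z_\nu$ and passing to the limit, we see that $g_t(Q)$ vanishes at $z_0$. So $t\in\mathcal{T}(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that no $\tau_0$ works. By Brody's theorem, Lemma \ref{lower} applies with $\mu_\nu=1$ and $\mu^*_\nu=0$. We get an entire curve $f$ with $i:=|\mathcal{I}(f)|\geqslant1$. Together with Corollary \ref{upper}, this yields
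$$q-2i+1\leqslant|\mathcal{T}(f)|\leqslant4(N-i)-2.$$
Hence $q\leqslant4N-2i-3\leqslant4N-5$, whereas $q=4n=4N-4$.
\end{proof}

\begin{corollary}\label{smooth}
Let $n\geqslant1$, $q=4n$, $d\geqslant8n$ and $\gamma:=(N+1)d^N\beta_0$. For every sufficiently large integer $\tau$, the equation
$$\tau^{\gamma}F_\tau+c_0^d+\cdots+c_N^d=0$$
has integer coefficients and defines a smooth Kobayashi hyperbolic hypersurface of degree $d$ in $\PP^{n+1}$.
\end{corollary}

\begin{proof}
Hyperbolicity is Theorem \ref{main} with $G=\tau^{-\gamma}\sum c_i^d$. The discriminant of forms of degree $d$ on $\PP^N$ is homogeneous of degree $(N+1)(d-1)^N$. Its value at $F_\tau+\eta\sum c_i^d$ is a polynomial $\Delta(\tau,\eta)$ of degree less than $\gamma$ in $\tau$. This polynomial is nonzero, because the Fermat hypersurface is smooth. The substitution $\eta=\tau^{-\gamma}$ sends its monomials to distinct powers of $\tau$. So $\Delta(\tau,\tau^{-\gamma})$ vanishes for only finitely many $\tau$.
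\end{proof}

\section{Hyperbolicity of complements}\label{sectioncomplement}

To pass from hypersurfaces to complements, we use Picard's theorem on the base of a pencil. This requires every member of the pencil to be hyperbolic, including the singular ones.

\begin{proposition}\label{pencil}
Let $N\geqslant2$, $q=4N-1$ and $d\geqslant8N-2$. If $|\tau|$ is large enough, then for every $(\mu:\mu^*)\in\PP^1$ the form $\mu F_\tau+\mu^*F^*_\tau$ vanishes on no entire curve of $\PP^N$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(\tau_\nu,\mu_\nu,\mu_\nu^*)$ with $\tau_\nu\to\infty$. Divide each pair $(\mu_\nu,\mu^*_\nu)$ by an entry of largest modulus. After extraction, Lemma \ref{lower} applies with $G_\nu=0$. With $i:=|\mathcal{I}(f)|$, Corollary \ref{upper} gives $q-2i\leqslant4(N-i)-2$. So $q\leqslant4N-2$, a contradiction.
\end{proof}

We also use the following theorem of M.~Green \cite{Gre77}.

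\begin{theorem}\label{green}
Let $D\subset\PP^N$ be a smooth hypersurface. If neither $D$ nor $\PP^N\setminus D$ contains an entire curve, then $\PP^N\setminus D$ is complete hyperbolic and hyperbolically embedded in $\PP^N$.
\end{theorem}

\begin{corollary}\label{complement}
Take $q$, $d$ and $\tau$ as in Proposition \ref{pencil}. Let $H$ be either the constant $1$ or the equation of a hyperbolic hypersurface of $\PP^N$, and put $\delta:=3d+\deg H$. For all small $\eta\neq0$, the hypersurface
$$D_\eta:=\Big\{\big((F_\tau)^3+(F^*_\tau)^3\big)H+\eta\,(c_0^\delta+\cdots+c_N^\delta)=0\Big\}$$
is smooth, and its complement is complete hyperbolic and hyperbolically embedded in $\PP^N$. This gives explicit examples in degree $24N-6$, and in every degree $\delta\geqslant32N-14$.
\end{corollary}

\begin{proof}
The hypersurface $D_0$ is the union of $\{H=0\}$ and of three members of the pencil. So it contains no entire curve. Suppose that an entire curve $f$ avoids $D_0$. It then avoids the base locus of the pencil, and $(F_\tau:F^*_\tau)\circ f$ is a holomorphic map $\C\to\PP^1$ omitting three values. This map is constant, so $f$ lies in a member of the pencil, which contradicts Proposition \ref{pencil}.

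Now suppose that, for some sequence $\eta_\nu\to0$, there are entire curves $f_\nu$ which lie in $D_{\eta_\nu}$ or avoid it. By Hurwitz's theorem, the limit curve given by Lemma \ref{brody} lies in $D_0$ or avoids it. We have just excluded both possibilities.

Since the Fermat hypersurface is smooth, $D_\eta$ is smooth for all but finitely many $\eta$. Theorem \ref{green} therefore applies for small $\eta\neq0$. For the last assertion take $d=8N-2$, and either $H=1$ or an equation of degree at least $8N-8$ given by Theorem \ref{main}.
\end{proof}

\end{document}
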